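# Exactly Obedient Persuasion with Independent Actions and Other Compact Priors

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study optimal Bayesian persuasion when the prior is described compactly, so that the number of states is exponential. For a receiver whose actions have independent payoffs, Dughmi and Xu (2016) showed that the optimal value is #P-hard to compute, and gave an approximation scheme that relaxes the receiver's incentives. This left open whether an optimal scheme can nevertheless be run efficiently, and how well one can do with exact incentives. We answer both questions. Running an optimal scheme is #P-hard, but an *exactly* obedient scheme with a $(1-\varepsilon)$ *fraction* of the optimal value can be run in time polynomial in the input length and $1/\varepsilon$. The algorithm is a reduction to a Bayesian version of the deviation-adjusted social welfare problem of Jiang and Leyton-Brown (2011). The reduction also applies to Markov priors, to several receivers, and to Bayesian mechanism design.

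## 1 Introduction

A basic question in the economics of information is what an informed party should reveal to those who act on her advice. In Bayesian persuasion (Kamenica & Gentzkow, 2011), a sender observes a random state and recommends an action, which the receiver follows only if doing so is in his interest. With several receivers, the resulting outcomes are Bayes correlated equilibria (Bergemann & Morris, 2016).

An optimal scheme solves a linear program with one variable for each state and recommendation. However, natural priors have far too many states to list. The standard example is that of *independent actions*: each action has its own type, which determines both parties' payoffs from that action, and the types are independent. The input then lists only the marginals. We ask whether the sender can persuade near-optimally in time polynomial in the length of this description.

The main work on this question is by Dughmi and Xu (2016). They gave an exact algorithm for identically distributed actions, and proved that the optimal value is #P-hard to compute for non-identical ones. This hardness result leaves open whether an optimal scheme can be *run* efficiently on a given state (see also Dughmi, 2017). For arbitrary priors, they gave a sampling algorithm that loses an additive $\varepsilon$ in value and violates the incentive constraints by $\varepsilon$. They also showed that the violation is unavoidable if the prior can only be sampled.

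A small violation can matter a great deal, because a receiver who declines a recommendation may leave the sender with nothing. Approximate obedience can be repaired when each action is optimal by a margin in some state (Chen & Lin, 2023). The loss grows as the margin and the state probabilities shrink, and for compact priors these can be exponentially small. Gradwohl et al. (2021) obtained constant-factor guarantees for independent actions under an additional assumption on the instance. To our knowledge, no approximation scheme with exact incentives was known.

In this article we give one. We start from an idea that Jiang and Leyton-Brown (2011) used for games with exponentially many strategy profiles. They put prices on the incentive constraints and observed that separating the dual program amounts to maximizing a *deviation-adjusted* welfare, with no constraints.[^1] In our setting the maximization is easy in each state. The difficulty is to average over states: the coefficients of a cutting plane can only be estimated, and estimates do not give exact obedience.

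We therefore cut with a different vector, one that a fresh sample of states can almost always reproduce exactly. Helly's theorem shows that such a vector exists with nearly the full adjusted welfare, and a linear program finds one. The vector can then be implemented, up to a scalar factor, by hiding the true state in a fresh sample. Incentive constraints are homogeneous, so the scalar does no harm. This gives a sufficient condition for tractability that applies to any representation of the prior.

We verify the condition for Markov priors with additively separable payoffs, which include independent actions. We also show that for independent actions the loss in value cannot be removed: running an exactly optimal scheme is #P-hard, even with three types per action. Finally, the same condition yields multiplicative approximation schemes with exact incentives for Bayesian mechanism design.

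[^1]: Dughmi et al. (2019) used the same Lagrangian to describe optimal persuasion schemes. Cai et al. (2012) gave a related reduction from revenue to welfare in auctions, with an additive error due to sampling.

## 2 Problem Formulation

A sender observes a state $\theta$ drawn from a prior $\mu$ with finite support $\Theta$. The receivers know $\mu$ but do not observe $\theta$. Let $S$ be the set of their action profiles. At state $\theta$ and profile $s$, receiver $p$ gets $u^p_s(\theta)$ and the sender gets $w_s(\theta)\ge0$. We write $js_{-p}$ for $s$ with $p$'s action replaced by $j$.

### 2.1 Obedient Schemes

A *scheme* recommends $s$ at state $\theta$ with probability $\varphi(\theta,s)$, and each receiver learns only his own component.

**Definition 1.** A scheme is *obedient* if, for every receiver $p$ and all actions $i,j$ of $p$,
$$\sum_\theta\mu(\theta)\sum_{s:\,s_p=i}\varphi(\theta,s)\big[u^p_s(\theta)-u^p_{js_{-p}}(\theta)\big]\ge0. \tag{1}$$

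Let $\mathrm{OPT}$ be the sender's largest expected payoff from an obedient scheme. An algorithm *runs* $\varphi$ if, given the instance and $\theta$, it outputs $s$ with probability $\varphi(\theta,s)$. Running times of randomized algorithms are expected times, so that we can sample rational probabilities exactly.

**Example 1.** One receiver has two actions. The first pays him $0$ and pays the sender $1$. The second pays the sender $0$. It pays the receiver $-1$ with probability $2^{-k}$, and $2^{1-k}$ otherwise. By pooling the rare state with about half of the common one, the sender gets more than $1/2$. A sample of size polynomial in $k$ almost surely misses the rare state, and an exactly obedient scheme for that sample earns $0$. Always recommending the first action violates (1) by less than $2^{-k}$, but the receiver ignores this advice and the sender again earns $0$.

### 2.2 Partial Schemes

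It is convenient to work more generally. Let $O$ be a finite set of outcomes, and attach to each $(\theta,o)$ an integer vector $Z(\theta,o)=(Z_0,\dots,Z_{D-1})$.

**Definition 2.** A *partial scheme* is a function $\varphi\ge0$ with $\sum_o\varphi(\theta,o)\le1$ for all $\theta$. With the remaining probability it *abstains*. Its *mean vector* is
$$z(\varphi)=\sum_{\theta,o}\mu(\theta)\varphi(\theta,o)Z(\theta,o).$$

We consider the linear program
$$\max\ z_0(\varphi)\quad\text{subject to}\quad z_c(\varphi)\ge0\quad(c=1,\dots,D-1). \tag{P}$$

For persuasion, take $O=S$ and $Z_0=w$. There is one further coordinate for each $(p,i,j)$, equal to the bracket in (1) if $s_p=i$ and to zero otherwise. We clear denominators by scaling.

A feasible partial scheme extends to an obedient scheme. Whenever it abstains, the sender recommends a correlated equilibrium of the complete-information game at $\theta$. For one receiver this is just a best action. Doing so adds a nonnegative amount to every coordinate. Hence (P) has value $\mathrm{OPT}$, and we use this name for the value of (P) in general.

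Throughout, $L$ is a size parameter with the following properties:

- States and outcomes have encodings of length at most $L$.
- We have $2\le D\le L$ and $|Z_c(\theta,o)|\le2^L$.
- The numbers $\mu(\theta)$ have a common denominator that is at most $2^L$.
- We can sample $\mu$, and evaluate $\mu$ and $Z$, in time polynomial in $L$.

We use two results from Grötschel et al. (1988). First, if the vertices of a polytope in $\mathbb R^D$ have bit size at most $b$, then it is defined by inequalities of bit size $\mathrm{poly}(D,b)$, and conversely (their Lemma 6.2.4). Second, given a separation oracle for a polyhedron defined by inequalities of bit size at most $b$, the ellipsoid method finds a point of it or reports that it is empty, using $\mathrm{poly}(D,b)$ time and oracle calls (their Theorem 6.4.1).

The mean vectors form a polytope whose vertices come from deterministic partial schemes and have size $\mathrm{poly}(L)$. By the first result, either $\mathrm{OPT}=0$ or $2^{-L'}\le\mathrm{OPT}\le2^L$, for a known $L'=\mathrm{poly}(L)$.

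## 3 The Bayesian Deviation-Adjusted Welfare Problem

Attach prices $y\ge0$ to the constraints of (P), and let $\ell_y=(1,y)\in\mathbb R^D$. For persuasion,
$$\ell_y\cdot Z(\theta,s)=w_s(\theta)+\sum_p\sum_j y^p_{s_p,j}\big(u^p_s(\theta)-u^p_{js_{-p}}(\theta)\big).$$
This is Jiang and Leyton-Brown's deviation-adjusted welfare at state $\theta$, with the sender's payoff in place of social welfare. Define
$$W_y(\theta)=\max\Big\{0,\ \max_o\ \ell_y\cdot Z(\theta,o)\Big\},\qquad F(y)=\sum_\theta\mu(\theta)W_y(\theta).$$
Every feasible $\varphi$ has $z_0(\varphi)\le\ell_y\cdot z(\varphi)\le F(y)$. Therefore
$$F(y)\ge\mathrm{OPT}\quad\text{for all }y\ge0. \tag{2}$$

We do not ask a subroutine to compute $F(y)$. It need only point roughly to the states that contribute to it.

**Definition 3.** The *Bayesian deviation-adjusted welfare problem with overhead $B$* is the following. Given a rational $y\ge0$, provide:

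1. a deterministic algorithm that maps each $\theta$ to a choice $o_y(\theta)$, either an outcome or abstention, that attains $W_y(\theta)$;
2. algorithms that exactly sample and evaluate a distribution $\nu$ on $\Theta$ such that
$$\mu(\theta)W_y(\theta)\le B\,F(y)\,\nu(\theta)\quad\text{for all }\theta. \tag{3}$$

**Theorem 1.** *Suppose that this problem can be solved in polynomial time with overhead $B=\mathrm{poly}(L)$, independent of $y$. Then a randomized algorithm builds, in time $\mathrm{poly}(L,1/\varepsilon)$, a partial scheme $\varphi$ that can be run in time $\mathrm{poly}(L,1/\varepsilon)$. The scheme is feasible for (P) whatever random choices are made in building it, and $\mathbb E[z_0(\varphi)]\ge(1-\varepsilon)\mathrm{OPT}$.*

We prove the bound $(1-5\varepsilon)\mathrm{OPT}$, with $1/\varepsilon\ge10$ an integer. Rescaling $\varepsilon$ then gives the theorem.

### 3.1 Reproducible Columns

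Let $X$ be a finitely supported random vector in $\mathbb R^D$. A *batch* consists of $K$ independent copies $X_1,\dots,X_K$. Its *zonotope* is
$$P=\Big\{\frac1K\sum_{t=1}^K\alpha_tX_t:\ \alpha\in[0,1]^K\Big\}.$$
Call a batch *$\eta$-accurate* if the empirical frequency of every open halfspace is within $\eta$ of its probability. By the theorem of Vapnik and Chervonenkis (1971), some $K=\mathrm{poly}(D,1/\eta,\log(1/\delta))$ makes a batch $\eta$-accurate with probability at least $1-\delta$, for every distribution of $X$.

The mean of $X$ need not lie in the zonotope of an accurate batch, as Example 1 suggests. The next lemma finds a substitute. Its proof is modeled on that of the centerpoint theorem (Rado, 1946). Recall Helly's theorem: a family of convex sets in $\mathbb R^D$ that is finite, or whose members are compact, has a common point if every subfamily of at most $D+1$ members does.

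**Lemma 1.** *Suppose that $0\le\ell\cdot X\le\Lambda$ always, and let $\eta\in(0,1)$. There is a point $z^*$ that lies in the zonotope of every $\eta$-accurate batch and satisfies*
$$\ell\cdot z^*\ge\mathbb E[\ell\cdot X]-(D+1)\eta\Lambda. \tag{4}$$

*Proof.* Realize $X$ on a nonatomic probability space. For $u\in\mathbb R^D$, let $E_u$ be an event of probability $\eta$ on which $u\cdot X$ takes its largest values. Define
$$h(u)=\mathbb E\big[(u\cdot X)^+\,\mathbf 1_{E_u^c}\big]=\int_0^\infty\big(\Pr[u\cdot X>a]-\eta\big)^+da.$$
Let $C_u$ be the set of points $z$ that satisfy (4), $u\cdot z\le h(u)$ and $\|z\|\le\mathbb E\|X\|$. It is compact and convex.

Given at most $D+1$ directions $u$, let $E$ be the union of their events $E_u$, and put $z=\mathbb E[X\mathbf 1_{E^c}]$. Then $u\cdot z\le h(u)$ for each of these directions. Since $\Pr[E]\le(D+1)\eta$, the point $z$ also satisfies (4), and the norm bound is clear. By Helly's theorem, some $z^*$ belongs to every $C_u$.

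For an $\eta$-accurate batch and any $u$,
$$\max_{z\in P}u\cdot z=\frac1K\sum_t(u\cdot X_t)^+=\int_0^\infty\frac{|\{t:u\cdot X_t>a\}|}{K}\,da\ge h(u)\ge u\cdot z^*.$$
No hyperplane separates $z^*$ from $P$, so $z^*\in P$. ∎

Now fix $y$ and solve the problem of Definition 3. Replace $\nu$ by $(\nu+\mu)/2$ and double $B$. The ratio $\rho(\theta)=\mu(\theta)/\nu(\theta)$ then lies in $[2^{-L},2]$. Round it down to a multiple $\tilde\rho(\theta)$ of $\varepsilon2^{-L}$, so that $(1-\varepsilon)\rho\le\tilde\rho\le\rho$. Put
$$X(\theta)=\tilde\rho(\theta)\,Z(\theta,o_y(\theta)),$$
with $X(\theta)=0$ in case of abstention. For $\theta\sim\nu$, condition (3) and the definition of $\rho$ give
$$0\le\ell_y\cdot X\le BF(y),\qquad \mathbb E[\ell_y\cdot X]\ge(1-\varepsilon)F(y). \tag{5}$$

Set $\eta=\varepsilon/((D+1)B)$, and let $K$ be large enough for $\eta$ and $\delta$. Draw $J$ independent batches, with zonotopes $P_1,\dots,P_J$. All of them contain $0$. The *column for $y$* is the point of $\bigcap_iP_i$ that lexicographically maximizes $(\ell_y\cdot z,z_0,\dots,z_{D-1})$. It can be computed by $D+1$ linear programs.

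**Lemma 2.** *The column $z$ for $y$ has the following properties.*

1. *Its bit size is $\mathrm{poly}(L,\log(1/\varepsilon),\log K)$, independently of $y$ and $J$.*
2. *With probability at least $1-J\delta$, we have $\ell_y\cdot z\ge(1-2\varepsilon)F(y)$.*
3. *The probability, over $z$ and a fresh batch, that $z$ lies outside the zonotope of that batch is at most $D/(J+1)$.*

*Proof.* (1) The vectors $(2^L/\varepsilon)X(\theta)$ are integral, with entries at most $2^{2L+1}/\varepsilon$ in absolute value. So the vertices of each $P_i$ have bit size of the stated order, and hence so do its defining inequalities. These inequalities together define $\bigcap_iP_i$, and $z$ is one of its vertices.

(2) With the stated probability all $J$ batches are accurate. The point $z^*$ of Lemma 1 then lies in their intersection. By (4) and (5), $\ell_y\cdot z^*\ge(1-2\varepsilon)F(y)$.

(3) This is the sampling argument of Calafiore and Campi (2005). Let $P_{J+1}$ be the fresh zonotope. Write $z(I)$ for the lexicographic maximum over $\bigcap_{i\in I}P_i$, and let $A=\{1,\dots,J+1\}$.

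The points that are lexicographically better than $z(A)$ form a convex set disjoint from $\bigcap_{i\in A}P_i$. Since the $P_i$ have a common point, Helly's theorem gives a set $I$ of at most $D$ indices whose intersection is already disjoint from this convex set. Thus $z(I)=z(A)$. For $i\notin I$ it follows that $z(A\setminus\{i\})=z(A)\in P_i$.

So at most $D$ indices $i$ have $z(A\setminus\{i\})\notin P_i$. The batches are exchangeable, so $J+1$ is such an index with probability at most $D/(J+1)$. ∎

### 3.2 Implementing a Mixture of Columns

Fix columns $z^1,\dots,z^k$, and let $y^r,\nu^r,\rho^r,\tilde\rho^r,X^r$ be the objects used to construct $z^r$. Fix a probability vector $\lambda$. We hide the true state in a sample, as Dughmi and Xu (2016) did, but we sample from the distributions $\nu^r$ instead of the prior. On state $\theta$, the scheme proceeds as follows.

1. For each $r'$, draw a list of $K$ independent states from $\nu^{r'}$.
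2. Draw $r\sim\lambda$ and a uniform $t\in\{1,\dots,K\}$. Overwrite entry $t$ of list $r$ with $\theta$.
3. Abstain unless, for every $r'$, the column $z^{r'}$ lies in the zonotope obtained by applying $X^{r'}$ to list $r'$.
4. Let $\theta^1,\dots,\theta^K$ be list $r$. Find $\alpha\in[0,1]^K$ with $\frac1K\sum_{t'}\alpha_{t'}X^r(\theta^{t'})=z^r$, using a deterministic algorithm that is not told $t$.
5. Output $o_{y^r}(\theta)$ with probability $\alpha_t\tilde\rho^r(\theta)/\rho^r(\theta)$, and otherwise abstain.

Let $\pi$ be the probability that the test in step 3 is passed when nothing is overwritten.

**Lemma 3.** *This partial scheme has mean vector exactly $\pi\sum_r\lambda_rz^r$.*

*Proof.* Condition on $r$ and $t$. Averaging over $\theta\sim\mu$ is the same as averaging over $\theta\sim\nu^r$ with the weight $\rho^r(\theta)$. When $\theta\sim\nu^r$, overwriting does not change the joint law of the lists. The weight cancels the denominator in step 5, so the conditional mean vector is
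$$\mathbb E\big[\mathbf 1_{\rm pass}\,\alpha_t\,X^r(\theta^t)\big],$$
where the expectation is over lists that have not been overwritten. Averaging over $t$ gives $\mathbb E[\mathbf 1_{\rm pass}\,z^r]=\pi z^r$. Now average over $r$. ∎

We never need to know $\pi$. All that matters for feasibility is that the same number multiplies every coordinate.

### 3.3 Generating the Columns

We use the ellipsoid method with approximate separation, in the manner of Carr and Vempala (2002).

*Proof of Theorem 1.* Try the thresholds $T=2^L(1-\varepsilon)^h$ for $h=0,1,\dots$, as long as $T\ge2^{-L'}/4$. For each threshold, run the ellipsoid method in the space of prices. Answer a query $y$ as follows.

- If some $y_c<0$, return the corresponding nonnegativity constraint.
- Otherwise compute a column $z$ for $y$. If $\ell_y\cdot z>T$, return the constraint $\ell_{y'}\cdot z\le T$ on the variable $y'$.
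- If $\ell_y\cdot z\le T$, abandon this threshold.

If the method outputs a point, submit that point as one more query.

Suppose a threshold is not abandoned. Then every answer in the run is a valid answer for the polyhedron defined by the returned constraints, whose bit size is bounded in advance by Lemma 2(1). The method cannot have found a point of this polyhedron, since the extra query would have cut it off. So the polyhedron is empty. By Farkas' lemma, there is a convex combination $\bar z$ of the returned columns with
$$\bar z_0>T,\qquad \bar z_c\ge0\quad(c\ge1).$$
We find $\bar z$ by linear programming, stop, and output the scheme of Section 3.2. If every threshold is abandoned, we output the scheme that always abstains, and set $\bar z=0$ and $\pi=1$. In both cases the mean vector is $\pi\bar z$, so the scheme is feasible.

Let $R$ bound the total number of columns computed. Choose $J=\lceil RD/\varepsilon\rceil$ and $\delta=\varepsilon/(RJ)$. These choices are consistent: $R$ is polynomial in $L$, $1/\varepsilon$ and $\log K$, while the required $K$ is polynomial in $L$, $1/\varepsilon$ and $\log R$. A sufficiently large $K=\mathrm{poly}(L,1/\varepsilon)$ satisfies both requirements, and gives the claimed running times.

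It remains to bound the value, for which we may assume $\mathrm{OPT}>0$. Each column uses fresh randomness, so Lemma 2 applies conditionally on the past. Let $\mathcal G$ be the event that the inequality in Lemma 2(2) holds for every column. Union bounds give
$$\Pr[\mathcal G]\ge1-\varepsilon,\qquad \mathbb E[1-\pi]\le\frac{RD}{J+1}\le\varepsilon.$$
On $\mathcal G$, inequality (2) shows that no threshold below $(1-2\varepsilon)\mathrm{OPT}$ is abandoned. We therefore stop at a threshold of at least $(1-\varepsilon)(1-2\varepsilon)\mathrm{OPT}\ge(1-3\varepsilon)\mathrm{OPT}$. Since $\bar z_0\ge0$ always,
$$\mathbb E[\pi\bar z_0]\ge(1-3\varepsilon)\,\mathrm{OPT}\cdot\mathbb E[\pi\mathbf 1_{\mathcal G}]\ge(1-5\varepsilon)\mathrm{OPT}.\qquad∎$$

**Commitment.** The construction does not look at the state, and feasibility holds for each of its possible outputs. The sender can therefore run it once and publish the result. Bad luck in the construction can lower her payoff, but cannot give a receiver a reason to deviate.

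## 4 The Bayesian Deviation-Adjusted Welfare Problem for Specific Representations

We now verify Definition 3 for particular representations. The substantive requirement is (3). It is easier to meet than it may appear, because any polynomial overhead is allowed.

### 4.1 Markov Priors with Separable Payoffs

Let $\theta=(\theta_1,\dots,\theta_d)$. A *Markov prior* has the form $\mu(\theta)=\prod_j\mu_j(\theta_j\mid\theta_{j-1})$, where $\theta_0$ is a dummy value and the rational tables $\mu_j$ are given explicitly. Product priors are a special case. A function is *separable* if it is given as $f(\theta)=\sum_jf_j(\theta_j)$, with explicit rational tables $f_j$. We take $L$ to be at least the length of the tables $\mu_j$.

The next lemma adapts the dynamic program for counting knapsack solutions of Gopalan et al. (2011).

**Lemma 4.** *Given a Markov prior and a separable $f$, one can construct in polynomial time a distribution $\nu$, exactly samplable and evaluable in polynomial time, such that*
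$$\mu(\theta)f(\theta)^+\le O(dL)\cdot\mathbb E_\mu[f^+]\cdot\nu(\theta)\quad\text{for all }\theta.$$

*Proof.* Let $G_j(x,a)=\Pr[\sum_{i>j}f_i(\theta_i)>a\mid\theta_j=x]$. Put $H_d(x,a)=\mathbf 1[a<0]$. Working backwards, let
$$\tilde H_{j-1}(x,a)=\sum_{x'}\mu_j(x'\mid x)\,H_j\big(x',a-f_j(x')\big),$$
and obtain $H_{j-1}$ by rounding the positive values of $\tilde H_{j-1}$ up to integer powers of $1+1/d$. By induction,
$$G_j\le H_j\le(1+1/d)^{d-j}G_j\le eG_j.$$
Each $H_j(x,\cdot)$ is a nonincreasing, right-continuous step function. Its positive values lie in $[2^{-L},e]$, so it has $O(dL)$ breakpoints. Each breakpoint is a sum of at most $d$ entries of the tables $f_i$. All of these functions can thus be computed in polynomial time. We omit the dummy argument of $G_0$ and $H_0$.

For $a$ with $H_0(a)>0$, define $\nu_a$ by drawing the coordinates in order. With $a_j=a-\sum_{i\le j}f_i(\theta_i)$, coordinate $j$ takes the value $\theta_j$ with probability
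$$\frac{\mu_j(\theta_j\mid\theta_{j-1})\,H_j(\theta_j,a_j)}{\tilde H_{j-1}(\theta_{j-1},a_{j-1})}.$$
If $f(\theta)>a$, then all of these factors are positive and $H_d(\theta_d,a_d)=1$. Since $\tilde H_j\le H_j$, the product telescopes to give
$$\nu_a(\theta)\ge\mu(\theta)/H_0(a). \tag{6}$$

Consider the number $0$ together with the positive breakpoints of $H_0$, and let $\mathcal A$ consist of those at which $H_0$ is positive. If $\mathcal A$ is empty, then $f\le0$ on $\Theta$ and we take $\nu=\mu$. Otherwise let $\nu$ be the uniform mixture of the $\nu_a$ for $a\in\mathcal A$.

Suppose $f(\theta)>0$, and let $a$ be the largest element of $\mathcal A$ strictly below $f(\theta)$. Because $H_0$ is positive on $[0,f(\theta))$, this element exists and $H_0$ is constant on $[a,f(\theta))$. By Markov's inequality,
$$H_0(a)\le e\Pr_\mu[f\ge f(\theta)]\le e\,\mathbb E_\mu[f^+]/f(\theta).$$
Combining this with (6) and $|\mathcal A|=O(dL)$ proves the lemma. ∎

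**Proposition 1.** *Suppose that the prior is Markov, the outcomes are listed explicitly, and every function $Z_c(\cdot,o)$ is separable. Then the Bayesian deviation-adjusted welfare problem can be solved in polynomial time with overhead $O(|O|dL)$.*

*Proof.* Find $o_y(\theta)$ by enumeration. Apply Lemma 4 to each separable function $f^o=\ell_y\cdot Z(\cdot,o)$, and mix the resulting distributions uniformly. At every state $W_y=(f^o)^+$ for some $o$, and $\mathbb E_\mu[(f^o)^+]\le F(y)$ for every $o$. This gives (3). ∎

**Theorem 2.** *Consider persuasion with a Markov prior, separable payoffs and nonnegative sender payoffs. Suppose that either*

1. *the payoffs are listed for every action profile, or*
2. *the game is symmetric in every state, the number of actions is fixed, and all payoffs are listed by action counts.*

*Then an exactly obedient scheme with expected sender payoff at least $(1-\varepsilon)\mathrm{OPT}$ can be built and run in time polynomial in the input length and $1/\varepsilon$.*

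*Proof.* In the first case, combine Theorem 1 with Proposition 1. The correlated equilibrium needed upon abstention is found by linear programming.

In the second case we symmetrize, following Papadimitriou and Roughgarden (2008) and Jiang and Leyton-Brown (2011). Let the outcomes be the vectors of action counts, of which there are polynomially many. For each pair $(i,j)$, use the single constraint obtained by summing (1) over the receivers. Its coefficients depend only on the counts, and they are separable.

Every obedient scheme satisfies the summed constraints. Conversely, given the counts, assign the actions to the receivers by a uniformly random permutation. Each receiver's constraint is then an equal share of the summed one. The same argument shows that a correlated equilibrium at a single state can be found by a linear program over counts. We conclude as in the first case. ∎

### 4.2 Independent Actions

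In the model of Dughmi and Xu (2016) there is one receiver, the prior is a product with one coordinate per action, and both payoffs from action $i$ depend only on $\theta_i$. Such payoffs are separable.

**Corollary 1.** *Persuasion with independent actions and nonnegative sender payoffs has a fully polynomial randomized approximation scheme whose output is exactly obedient.*

The guarantee is multiplicative even when $\mathrm{OPT}$ is exponentially small. It is natural to ask whether we can also take $\varepsilon=0$. Hardness of the optimal value does not by itself answer this question, since a rule can be easy to apply while its expected payoff is hard to compute. We show that the rule itself is hard here, as Daskalakis et al. (2014) showed for optimal multi-item auctions.

**Theorem 3.** *Suppose that a randomized polynomial-time algorithm runs an optimal obedient scheme for every instance with independent actions, nonnegative sender payoffs and at most three types per action. Then $\mathrm P^{\#\mathrm P}=\mathrm{BPP}$.*

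The proof appears in Appendix A. It uses rare types to force the optimal dual prices to be close to the weights of a knapsack instance.

### 4.3 Mechanism Design

Now let $\theta_i$ be the private type of agent $i$. The types are independent, with explicit marginals $\mu_i$. Type $t$ of agent $i$ has utility $v_i(t,o)$ for outcome $o$. Abstention is a status quo, at which all utilities and the objective are zero. Bayesian incentive compatibility (BIC) corresponds to the coordinates
$$Z_{i,t,t'}(\theta,o)=v_i(t,o)\left(\frac{\mathbf 1[\theta_i=t]}{\mu_i(t)}-\frac{\mathbf 1[\theta_i=t']}{\mu_i(t')}\right).$$
Interim individual rationality (IR) corresponds to the same expression without the second term. These functions are separable, so Theorem 1 and Proposition 1 give the following.

**Corollary 2.** *For social choice without money among explicitly listed alternatives, an exactly BIC and interim IR mechanism achieving a $(1-\varepsilon)$ fraction of the optimal welfare gain over the status quo can be built and run in time polynomial in the input length and $1/\varepsilon$.*

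Exact optimization over interim allocation rules is #P-hard already for two alternatives (Gopalan et al., 2015). The usual way to repair approximate BIC adjusts payments (e.g., Cai et al., 2021), which are unavailable here.

Theorem 1 also allows exponentially many outcomes. Consider additive bidders with explicitly listed types, $m$ items, and a downward-closed family $\mathcal F$ of feasible allocations. Cai et al. (2012, 2021) reduced revenue maximization in this setting to welfare maximization, with an additive loss. Cai et al. (2022) suggested that a multiplicative version should be possible.

**Corollary 3.** *If linear functions can be maximized over $\mathcal F$ in polynomial time, then an exactly BIC and interim IR auction with a $(1-\varepsilon)$ fraction of the optimal revenue can be built and run in time polynomial in the input length and $1/\varepsilon$.*

*Proof.* Let $C$ be the largest value of any type for the set of all items. In an optimal auction each bidder has a type with zero utility, since otherwise all her payments could be raised. That type would gain from any report with a negative interim payment. Together with IR, this places all interim payments in $[0,C]$. We may therefore let an outcome be an allocation $x\in\mathcal F$ together with payments $q_i\in\{0,C\}$.

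The adjusted welfare has the form
$$\sum_{i,j}a_{ij}(\theta_i)x_{ij}+\sum_ib_i(\theta_i)q_i,$$
which we can maximize by assumption. Put $g_i(t)=\sum_ja_{ij}(t)^++Cb_i(t)^+$, where the sum is over the items that bidder $i$ can feasibly receive. Then $W_y(\theta)\le\sum_ig_i(\theta_i)$. By downward closure, each term of $g_i(\theta_i)$ is at most $W_y(\theta)$. Hence $\mu_i(t)g_i(t)\le(m+1)F(y)$.

Let $\tau$ be the number of pairs $(i,t)$, and let $\nu$ be the uniform mixture of the distributions $\mu(\cdot\mid\theta_i=t)$. Then
$$W_y(\theta)\le(m+1)F(y)\sum_i\frac1{\mu_i(\theta_i)}=(m+1)\,\tau\,F(y)\,\frac{\nu(\theta)}{\mu(\theta)}.$$
This is (3) with $B=(m+1)\tau$, and Theorem 1 applies. ∎

## 5 Conclusion and Open Problems

We have reduced near-optimal persuasion with exact incentives to two tasks: maximizing deviation-adjusted welfare in a given state, and sampling states roughly in proportion to their contribution to it. For independent actions this gives a fully polynomial approximation scheme, while running an exactly optimal scheme is #P-hard. Several questions remain.

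**Compact games with compact priors.** Theorem 1 permits exponentially many action profiles, but for such persuasion problems we have verified (3) only under symmetry. Polymatrix games on trees are a natural next case. Their adjusted welfare can be maximized in each state (Jiang & Leyton-Brown, 2011), so only the sampler is missing.

**Limited communication.** Our scheme may recommend any action. If the sender has fewer signals than the receiver has actions (Gradwohl et al., 2021), she must also choose which actions to use, and this choice is not a linear program.

**Derandomization.** Lemma 4 is deterministic, but our columns and their implementation rely on sampling. We do not know whether a near-optimal obedient scheme can be found whose recommendation probabilities are computable exactly in polynomial time.

## A Proof of Theorem 3

We reduce from the #P-complete problem #Knapsack: given positive integers $a_1,\dots,a_{n-1}$ and $\beta$, count the subsets of total weight at most $\beta$. Double all the weights, add the weight $a_n=2\beta+1$, and let $x^*$ be the $n$-th unit vector. The answer is now
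$$N=|\{x\in\{0,1\}^n:a\cdot x<a\cdot x^*\}|,$$
and no other $x$ has the same weight as $x^*$. Since $1\le N\le2^{n-1}$, binary search reduces the problem to deciding whether $q\le N$ for a given integer $q\in[1,2^{n-1}]$.

**The instance.** Put
$$A=\sum_ia_i,\qquad M=(10\cdot2^nA)^4,\qquad g=M^{-2},\qquad \kappa=q2^{-n}.$$
There are $n+2$ independent actions.

- Action $0$ pays the receiver $0$. With probability $g$ it is *good* and pays the sender $M^2+4A$. Otherwise it pays her $0$.
- Action $i\in\{1,\dots,n\}$ is *rare* with probability $p_i=M^{-3}$, and then pays the receiver $r_i=-b_i$, where $b_i=M^2/a_i$. Otherwise it pays him $r_i=1+x_i$ for a uniform bit $x_i$.
- Action $n+1$ is *rare* with probability $p_{n+1}=M^{-5}$, and then pays him $r_{n+1}=-b_{n+1}$, where $b_{n+1}=\kappa M^3$. Otherwise it pays him $r_{n+1}=1$.

Every action other than $0$ pays the sender $M^2$. Her gain $\sigma$ from action $0$ is therefore $4A$ if it is good and $-M^2$ otherwise.

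Let $\psi(\theta)$ be the probability of recommending action $0$. In an obedient scheme, $\psi$ is feasible for
$$\max\ \mathbb E[\psi\sigma]\quad\text{subject to}\quad\mathbb E[\psi r_i]\le0\ \ (1\le i\le n+1),\quad0\le\psi\le1. \tag{7}$$
Conversely, any feasible $\psi$ extends to an obedient scheme by pooling the remaining probability into one signal. The best response to that signal is not action $0$, because $\mathbb E[(1-\psi)r_{n+1}]\ge\mathbb E[r_{n+1}]>0$. Thus every optimal scheme yields an optimal solution $\psi$ of (7).

Fix such a $\psi$ and optimal dual prices $y\ge0$, and let $h=\sigma-\sum_iy_ir_i$ be the adjusted welfare. By complementary slackness, $\psi=1$ where $h>0$, $\psi=0$ where $h<0$, and constraint $i$ is tight if $y_i>0$. By strong duality, $\mathbb E[h^+]$ equals the value of (7), which is at most $4Ag$.

**Upper bounds on the prices.** Let $Y=\max_iy_i$. With probability at least $p_i/2$, action $i$ is the only rare action, and then $h\ge y_ib_i-M^2-2nY$. Hence
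$$y_ib_i\le M^2+2nY+8Ag/p_i.$$
Explicitly,
$$y_i\le a_i\Big(1+\frac{2nY}{M^2}+\frac{8A}M\Big)\ \ (i\le n),\qquad y_{n+1}\le2^n\Big(\frac1M+\frac{2nY}{M^3}+8A\Big).$$
Applying these bounds to an index that attains $Y$ gives $Y\le18\cdot2^nA\le M/n$. Substituting back gives $y_i\le a_i(1+10A/M)$ for $i\le n$. Therefore
$$\sum_{i\le n}(y_i-a_i)^+<1/4. \tag{8}$$

**The number of states used.** Call a state *plain* if action $0$ is good and no action is rare. Plain states correspond to vectors $x\in\{0,1\}^n$. They all have the same probability $\gamma$, where
$$(1-2nM^{-3})\,g2^{-n}\le\gamma\le g2^{-n}.$$
Let $U=\sum_x\psi(x)$, summed over the plain states.

By (8), plain states have $h\ge2A-\frac12-y_{n+1}$. If $y_{n+1}<1$, then $\psi=1$ on all of them, and $\mathbb E[\psi r_{n+1}]\ge2^n\gamma-\kappa g>0$. This is infeasible, so $y_{n+1}\ge1$ and constraint $n+1$ is tight.

When action $n+1$ is rare, $h\ge\kappa M^3-M^2-2M>0$, so $\psi=1$. Tightness then says that $\psi$ has total mass $\kappa g$ on the states where action $n+1$ is not rare. Among these, the states in which action $0$ is not good and no action is rare have $h<0$. The states in which some action $i\le n$ is rare have total probability at most $nM^{-3}$. It follows that $\kappa g-nM^{-3}\le U\gamma\le\kappa g$, and so
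$$|U-q|\le1/10. \tag{9}$$

**Lower bounds on the prices.** Suppose that $y_i<a_i$ for some $i\le n$. Then $h<0$ whenever $i$ is the only rare action and action $0$ is not good. So the states in which $i$ is rare and $\psi>0$ have total probability at most
$$p_i\,(g+nM^{-3}+M^{-5})\le2gp_i.$$
They contribute at least $-2g/M$ to $\mathbb E[\psi r_i]$. By (9), the plain states contribute at least $U\gamma\ge g2^{-n-1}$, and all other contributions are nonnegative. Constraint $i$ is violated, a contradiction. Thus $y_i\ge a_i$ for all $i\le n$.

**Reading off the count.** On plain states, $h(x)$ is a constant minus $\sum_{i\le n}y_ix_i$. By (8) and the lower bounds, this sum lies in $[a\cdot x,\ a\cdot x+\frac14)$. The weights are integers. So the $N$ vectors lighter than $x^*$ have $h(x)>h(x^*)$, and all other vectors $x\ne x^*$ have $h(x)<h(x^*)$.

If $\psi(x^*)>0$, then $h(x^*)\ge0$, so $\psi=1$ on all lighter vectors and $U\ge N+\psi(x^*)$. If $\psi(x^*)<1$, then $h(x^*)\le0$, so $\psi=0$ on all heavier vectors and $U\le N+\psi(x^*)$. With (9), these statements give
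$$q\le N\ \Longrightarrow\ \psi(x^*)\le\tfrac1{10},\qquad q>N\ \Longrightarrow\ \psi(x^*)\ge\tfrac9{10}.$$

The instance has polynomial size. Running any optimal scheme on the plain state $x^*$ therefore decides whether $q\le N$ with error probability at most $1/10$. Repetition and binary search compute $N$ with bounded error in polynomial time, and hence $\mathrm P^{\#\mathrm P}=\mathrm{BPP}$. ∎
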